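\documentclass[12pt, oneside]{article}
\usepackage{amsmath,amsfonts,amssymb,theorem}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}

\newcommand{\Ot}{\widetilde{\mathcal O}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\fE}{{\mathfrak E}}
\newcommand{\fF}{{\mathfrak F}}
\newcommand{\fT}{{\mathfrak T}}
\newcommand{\fe}{{\mathfrak e}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\pf}{\noindent{\bf Proof.}\ }
\newcommand{\eop}{\hfill$\Box$\vskip .3cm}

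\begin{document}

\title{The direct images of a tame harmonic bundle\\
under a proper K\"ahler morphism}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $f:X\to Y$ be a proper surjective holomorphic map between
connected complex manifolds of dimensions $n$ and $m$, with $X$
K\"ahler, and put $d=n-m$. Let $D=\bigcup D_i\subset X$ and
$Q=\bigcup Q_j\subset Y$ be simple normal crossing divisors with
$f^{-1}(Q)\subset D$, and write $f^*Q_j=\sum_i\mu_{ij}D_i$. Call
$D_i$ {\it vertical} if some $\mu_{ij}$ is positive and {\it
horizontal} otherwise, so that $D=D_V+D_H$. We assume that, over
$Y^o=Y\setminus Q$, the map $f$ is submersive on $X$ and on every
intersection of components of $D$. Nothing is required over $Q$,
where the fibres may be non-reduced and may jump in dimension. By
Hironaka's theorem, any dominant morphism of smooth
quasi-projective varieties can be compactified to such a map once
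its base has been shrunk.

Let $(E,\theta,h)$ be a tame harmonic bundle on $X\setminus D$. For
a real vector $b=(b_i)$, let $E_b$ be the sheaf on $X$ of
holomorphic sections of norm $O(\prod|z_i|^{-b_i-\epsilon})$ for
all $\epsilon>0$, where $z_i$ is a local equation of $D_i$. The
$E_b$ and $\theta$ form the {\it parabolic Higgs bundle} of $E$.
The $L^2$-cohomology groups of $E$ along the fibres of $f$ form
tame harmonic bundles $F^q$ on $Y^o$, $0\le q\le 2d$ (cf.\ \S2),
which have their own parabolic Higgs bundles $F^q_a$, $a=(a_j)$.
The {\it direct image problem} of non-abelian Hodge theory is to
compute the $F^q_a$ from the $E_b$ and $\theta$ alone, without
knowing the harmonic metric.

Fix $a$ and put $b=f^*a=(\sum_j\mu_{ij}a_j)_i$. Denote the unit
vectors by $\delta_i$. For a set $K$ of horizontal indices and
small $\epsilon>0$, the quotient
$\Gr_KE_b=E_b/\sum_{i\in K}E_{b-\epsilon\delta_i}$ is a vector
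bundle on $D_K=\bigcap_{i\in K}D_i$. The residues of $\theta$ induce
commuting endomorphisms $N_i$, $i\in K$, of this bundle; let $N_K$
be their product. Let $I^p_a\subset\Omega^p_X(\log D)\otimes E_b$
consist of the forms whose residue along $D_K$, projected to
$\Gr_KE_b$, takes values in $\im N_K$ for every $K$. This gives the
{\it intersection Higgs complex}
\[
(*)\qquad\qquad I^0_a\stackrel{\theta}{\to}I^1_a
\stackrel{\theta}{\to}\cdots\stackrel{\theta}{\to}I^n_a .
\]
Next, let $\cS={\rm Sym}\,T_Y(-\log Q)$, so that an $\cS$-module is
a logarithmic Higgs sheaf on $Y$. Take dual local frames $\gamma_j$
of $\Omega^1_Y(\log Q)$ and $\eta_j$ of $T_Y(-\log Q)$, and let
$\tau$ be multiplication by $\sum f^*\gamma_j\otimes\eta_j$. With
$C^p_a=I^p_a\otimes f^*\cS$ we have a complex of $f^*\cS$-modules
\[
(**)\qquad\qquad C^0_a\stackrel{\theta-\tau}{\longrightarrow}C^1_a
\stackrel{\theta-\tau}{\longrightarrow}\cdots
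\stackrel{\theta-\tau}{\longrightarrow}C^n_a .
\]
Write $\omega_Y$ for the canonical bundle. Our main result solves
the direct image problem for tame harmonic bundles.

\vskip 3mm\noindent{\bf Theorem A.} {\it For all $q$ and $a$ there
is a natural isomorphism of logarithmic Higgs sheaves
\[
R^{q+m}f_*C^{\bullet}_a\simeq\omega_Y(Q)\otimes F^q_a ,
\]
compatible with the maps induced by $a\le a'$. In particular, the
left side is locally free of finite rank over $\mathcal O_Y$, and
it vanishes unless $0\le q\le 2d$.}

\vskip 3mm
Call $f$ {\it log smooth} if $f^*\Omega^1_Y(\log Q)$ is a subbundle
of $\Omega^1_X(\log D)$. In this case let $I^p_{X/Y,a}$ be the image
of $I^p_a$ in $\Omega^p_{X/Y}(\log D)\otimes E_b$. The formula then
becomes a relative one.

\vskip 3mm\noindent{\bf Theorem B.} {\it If $f$ is log smooth, then
$F^q_a\simeq R^qf_*(I^{\bullet}_{X/Y,a},\theta)$, and the Higgs field
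of $F^q_a$ is the Gauss--Manin connecting map of the complex $(*)$.}

\vskip 3mm\noindent{\bf Remarks.} 1) For smooth projective maps
without divisors the problem was solved by Simpson \cite{si1}.
Donagi, Pantev and Simpson \cite{dps} solved it for semistable
families of curves, assuming that the residues of $\theta$ are
nilpotent. They use an $L^2$ Dolbeault complex defined by monodromy
weight filtrations, as in Zucker's work \cite{zuc}, and analyse the
$V$-filtration at the nodes. They also discuss extensions to higher
dimensions; see further \cite[\S12]{dps2}. Donagi and Pantev
\cite[\S2]{dp} conjecture that a relative Dolbeault complex,
modified along the horizontal divisor, computes direct images more
generally, and they reach arbitrary maps through semistable
reduction. Theorem B supplies such a complex in every relative
dimension, for arbitrary residues and multiplicities. When $D_H$ is
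smooth and the residues are nilpotent, it is quasi-isomorphic to
the complex defined by weights (cf.\ \S6). Theorem A needs no
reduction of $f$ at all.

2) For constant coefficients and log smooth maps to a curve,
Theorem B goes back to Steenbrink \cite{st}; for variations of Hodge
structure and log smooth maps, see Kato, Matsubara and Nakayama
\cite{kmn}. The complex $(*)$ is the Higgs form of the intersection
complex of Cattani--Kaplan--Schmid \cite{cks} and Kashiwara--Kawai
\cite{kk}; related complexes occur in \cite{mo3, sz}. The shape of
$(**)$ is that of Laumon's formula for filtered direct images
\cite{la}. Logarithmic direct images of Hodge modules, for a smooth
boundary divisor, were studied by Wei \cite{we}.

\vskip 3mm
We give two applications. In the first, a parabolic Higgs bundle is
always locally abelian, and its characteristic numbers are the
degrees of its parabolic ${\rm ch}_1$ and ${\rm ch}_2$ with respect
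to a polarization.

\vskip 3mm\noindent{\bf Theorem C.} {\it Let $X$ and $Y$ be
projective, and let $(E_b,\theta)$ be a polystable parabolic Higgs
bundle on $(X,D)$ with vanishing characteristic numbers. For each
$q$, the sheaves
$\omega_Y(Q)^{-1}\otimes R^{q+m}f_*C^{\bullet}_a$ form a polystable
parabolic Higgs bundle on $(Y,Q)$ with vanishing characteristic
numbers. If $E$ corresponds to a semisimple local system $L$ with
trivial filtrations, this bundle corresponds to the local system
$y\mapsto IH^q(f^{-1}(y),L)$ on $Y^o$.}

\vskip 3mm
The second application concerns spectral sheaves. Regard $E_b$ as a
sheaf ${\bf E}_b$ on the logarithmic cotangent bundle
$T^*_X(\log D)$, and consider the natural maps
\[
T^*_X(\log D)\stackrel{\kappa}{\longleftarrow}
X\times_YT^*_Y(\log Q)\stackrel{\pi}{\longrightarrow}T^*_Y(\log Q).
\]

\noindent{\bf Theorem D.} {\it Suppose that $N_i$ is invertible on
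$\Gr_iE_b$ for every horizontal $i$; for example, suppose that
$D_H=0$. Then the spectral sheaf of $\omega_Y(Q)\otimes F^q_a$ is
$R^{q-d}\pi_*\big(L\kappa^*{\bf E}_b\otimes\omega_X(D)\big)$.}

\vskip 3mm
The idea of the proof is the following. The complex $(**)$ is the
fibre at $\lambda=0$ of a complex of modules over logarithmic
$\lambda$-differential operators. The decomposition theorem of
Sabbah and Mochizuki describes the direct image of this complex
only after the scalars are extended to all $\lambda$-differential
operators, and this extension loses information over $Q$. We
recover it by twisting with rank one harmonic bundles from the base.
A generic parabolic weight removes the summands supported on $Q$,
as in Beilinson's use of a generic twist \cite{be}. Varying the
residue translates the logarithmic cotangent bundle, so that
Nakayama's lemma can be applied at each of its points.

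The paper is organized as follows. In \S2 we state the results on
harmonic bundles and twistor modules that we use without proof. In
\S3 we put the products of residues in normal form. In \S4 we show
that the intersection complex gives a resolution of the twistor
module of $E$. Theorem A is proved in \S5, and the other theorems
in \S6. The appendix contains two facts of algebra. Wild harmonic
bundles are not treated.

\section{Tame harmonic bundles and twistor modules}

For a complex manifold $Z$, let $\Ot_Z$ be the restriction to
$Z\times\{0\}$ of the sheaf of holomorphic functions on
$Z\times\mathbb C_\lambda$. Thus all objects below are germs along
$\lambda=0$. Let $\cR_Z$ be the sheaf of rings generated by $\Ot_Z$
and the operators $\eth_i=\lambda\,\partial/\partial z_i$. A flat
$\lambda$-connection $\nabla=\sum dz_i\otimes\eth_i$ on a module
$\mathfrak M$ is the same as a left $\cR_Z$-structure, and
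$\omega_Z\otimes\mathfrak M$ is then a right $\cR_Z$-module.

For $u=(c,\alpha)\in\mathbb R\times\mathbb C$, call $c$ the {\it
weight} of $u$ and put
\[
\fe(u)=\alpha-c\lambda-\overline\alpha\lambda^2 .
\]
The map $\fe$ is $\mathbb R$-linear and injective. In particular,
$\fe(u)$ is not a zero divisor in $\Ot_Z$ if $u\ne0$. The first
result we need is due to Mochizuki \cite[Chapters 8 and 12]{mo1}.

\begin{thm}
A tame harmonic bundle $E$ on $X\setminus D$ determines a locally
free $\Ot_X(*D)$-module $\cE$ with a flat $\lambda$-connection
$\nabla$, and an exhaustive increasing family of locally free
$\Ot_X$-submodules $\cE_b$, with the following properties.

1) $\nabla$ is logarithmic on $\cE_b$, and
$(\cE_b/\lambda\cE_b,\nabla)=(E_b,\theta)$.

2) Near a point $x$ where $D=\{z_1\cdots z_l=0\}$, there are a frame
$(v_p)$ of $\cE$ and weights $w(v_p)\in\mathbb R^l$ such that, for
all $b$,
\[
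\cE_b=\bigoplus_p\Ot_X\cdot
\prod_iz_i^{-\lfloor b_i-w_i(v_p)\rfloor}v_p .
\]

3) The characteristic polynomial of the residue $\Res_i\nabla$ on
$\cE_b/\cE_{b-\epsilon\delta_i}$ is a product of factors
$T-\fe(u)$ with $u$ of weight $b_i$.

4) The free $\mathbb C\{\lambda\}$-module
$\Gr_b(x)=\cE_{b,x}/(\sum_{i\le l}\cE_{b-\epsilon\delta_i,x}
+\mathfrak m_x\cE_{b,x})$ is a direct sum of submodules, stable
under the residues, on each of which
$\Res_i\nabla=\fe(u_i)+\mathcal N_i$ with $\mathcal N_i$ nilpotent.
Any product of the $\mathcal N_i$ has constant rank near
$\lambda=0$.
\end{thm}

Here $\mathfrak m_x$ is generated by the coordinates of $X$ at $x$.
The last assertion follows from the limit mixed twistor theorem.
Each summand is the germ of a mixed twistor structure, $\mathcal N_i$
is a morphism from it to a Tate twist of it, and morphisms of mixed
twistor structures have constant rank \cite{si2}.

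The basic example is the rank one harmonic bundle $L(u)$,
$u=(c,\alpha)$, on a punctured disc with coordinate $t$. It has a
holomorphic frame of norm $|t|^{-c}$ and Higgs field
$\alpha\,dt/t$. Its module $\cL_u$ has a generator $\ell_u$ of
weight $c$ with $\nabla\ell_u=\fe(u)\,dt/t\otimes\ell_u$. Tensoring
a tame harmonic bundle with a pull-back of $L(u)$ tensors its module
with the pull-back of $\cL_u$ and shifts the filtration by the
weights of the pull-back of $\ell_u$.

Let $\cE_{<1}$ be the union of the $\cE_b$ with all $b_i<1$. The
{\it minimal extension} of $E$ is
\[
\fE=\cR_X\cdot\cE_{<1}\subset\cE .
\]
It underlies a polarized regular pure twistor $\mathcal D$-module,
and conversely such a module with strict support $X$, smooth off
$D$, comes from a tame harmonic bundle in this way
\cite[Chapters 15 and 19]{mo1}. We write direct images without
shift:
\[
f_+\fE=Rf_*\big(\Omega^{\bullet}_X\otimes\fE
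\otimes_{f^{-1}\Ot_Y}f^{-1}\cR_Y\big).
\]
In local coordinates $t_j$ on $Y$ the differential is
\begin{equation}\label{diff}
{\bf d}(\phi\otimes P)=\nabla\phi\otimes P
+\sum_jf^*dt_j\wedge\phi\otimes\eth_jP .
\end{equation}
The cohomology sheaves are right $\cR_Y$-modules.

The second result we need is the decomposition theorem. It is due
to Sabbah and Mochizuki for projective maps \cite{sa, mo1}, and to
Mochizuki for K\"ahler maps \cite[Theorem 1.7]{mo3}. It says that
the cohomology sheaves of $f_+\fE$ underlie polarizable pure twistor
$\mathcal D$-modules. These have no $\lambda$-torsion and decompose
according to their strict supports. Over $Y^o$ the map $f$ is
non-characteristic for $\fE$, so they are smooth there. The theorem
therefore takes the following form.

\begin{thm}
The sheaf $H^{q+m}(f_+\fE)$ has no $\lambda$-torsion, and
\[
H^{q+m}(f_+\fE)=(\omega_Y\otimes\fF^q)\oplus\fT^q .
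\]
Here $\fF^q$ is the minimal extension of a tame harmonic bundle
$F^q$ on $Y^o$, which is zero unless $0\le q\le2d$. Each local
section of $\fT^q$ is killed by a power of an equation of $Q$.
\end{thm}

This defines the direct images $F^q$, as in \cite{dps, dp}. Their
fibres are the $L^2$-cohomology groups of $E$ on the fibres of $f$,
by \cite[Theorem 1.3]{mo3}. We denote the modules that Theorem 1
attaches to $F^q$ by $\cF^q$ and $\cF^q_a$.

We shall recognize these filtrations by the following standard
argument.

\begin{lem}\label{lattice}
Let $\cF$ be the module of a tame harmonic bundle on $Y^o$. Let $y$
be a smooth point of $Q$, let $t$ be a local coordinate defining
$Q$, and write $\nabla_t=t\eth_t$. Let $\cG$ be a subgroup of
$\cF_{c,y}$ for some $c\in\mathbb R$. Suppose that
$\beta(\nabla_t)\cG\subset t\cG$, where $\beta$ is a product of
factors $T-\fe(u)$ with $u$ of weight $\le a$. Then
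$\cG\subset\cF_{a,y}$.
\end{lem}

\pf If not, take $c$ minimal; then $c>a$, and $\cG$ has nonzero
image in $\cF_c/\cF_{c-\epsilon}$. This image is killed by
$\beta(\Res\nabla)$. By Theorem 1, 3), the determinant of
$\beta(\Res\nabla)$ is a product of terms $\fe(u'-u)$ with $u'$ of
weight $c$, hence is nonzero. So $\beta(\Res\nabla)$ is injective,
a contradiction.\eop

\section{Adapted frames and the images of the residues}

This section and the next do not involve $f$. They apply to any
division of the components of $D$ into horizontal and vertical ones.

We work in the stalks at a point $x$ where $D=\{z_1\cdots z_l=0\}$.
Let $H\subset\{1,\dots,l\}$ be the set of horizontal indices. Put
$\nabla_i=z_i\eth_i$ for $i\le l$ and $\nabla_i=\eth_i$ for $i>l$.
These operators commute and preserve every $\cE_c$. For a set $K$
of indices, let $\nabla_K$ and $z_K$ denote the products of the
$\nabla_i$ and of the $z_i$ over $i\in K$.

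Fix $b$ with $b_i=0$ for $i\in H$. For $K,L\subset H$ put
\[
\cV=\cE_b,\qquad \cV^{<L}=\cE_{b-\epsilon\sum_{i\in L}\delta_i},
\qquad G_K=\cV\Big/\sum_{i\in K}\cV^{<\{i\}} .
\]
Write $[v]_K$ for the class of $v\in\cV$ in $G_K$. If $L$ is disjoint
from $K$, let $G_K^{<L}$ be the image of $\cV^{<L}$. The operator
$\nabla_K$ induces a linear endomorphism $N_K$ of $G_K$. We allow
$K=\emptyset$, for which $G_K=\cV$ and $N_K=1$.

The module $G_K$ is filtered by the images of the $\cE_c$ with
$c\le b$ and $c_i=0$ for $i\in K$. A frame of $G_K$ over
$\Ot_{D_K}$, with weights in $\prod(b_i-1,b_i]$, is {\it adapted} if
it describes this filtration by the formula of Theorem 1, 2).
Adapted frames exist by that theorem. They show that $G_K^{<L}$ is
the kernel of $G_K\to\bigoplus_{i\in L}G_{K\cup\{i\}}$.

\begin{lem}\label{normal}
There are an integer $\rho$ and adapted frames $(v_p)$ and $(v'_p)$
of $G_K$ such that $N_Kv_p=v'_p$ and $w(v_p)=w(v'_p)$ for
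$p\le\rho$, while $N_Kv_p=0$ for $p>\rho$.
\end{lem}

\pf The graded fibre of $G_K$ at $x$ is $\Gamma=\bigoplus\Gr_c(x)$,
the sum over $c\in\prod(b_i-1,b_i]$ with $c_i=0$ for $i\in K$. Let
$\rho$ be the rank of $N_K$ on $\Gamma/\lambda\Gamma$. On a summand
as in Theorem 1, 4), each factor of $N_K$ has the form
$\fe(0,\alpha_i)+\mathcal N_i$. It is invertible if $\alpha_i\ne0$,
and it equals $\mathcal N_i$ otherwise. Hence $N_K$ has rank $\rho$
on $\Gamma$ for all small $\lambda$.

We claim that $\rho$ is also the generic rank of $N_K$ on $G_K$.
Take representatives of the germs, and a small $\lambda_0\ne0$
outside a countable set. We may assume that the generic rank is
attained on the slice $\lambda=\lambda_0$. We may also assume that,
for each $i$, the numbers $\fe(u)(\lambda_0)/\lambda_0$ are distinct
modulo $\mathbb Z$ as $u$ runs through the elements occurring in
the residue of $\cV$ along $D_i$. Indeed, their weights differ by
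less than $1$, and $\fe(u)-\fe(u')-r\lambda=\fe(u-u'+(r,0))$.

On this slice the operators $\lambda_0^{-1}\nabla_i$, $i\notin K$,
define a flat logarithmic connection on $G_K$ with non-resonant
residues, and $N_K$ is parallel. Such a connection has constant
coefficients in a suitable frame, and its parallel endomorphisms
are constant in that frame (cf.\ \cite[II, \S5]{de}). So $N_K$ has
constant rank on the slice. In the fibre at $x$, the joint
generalized eigenspaces of the residues split the filtration and
are stable under $N_K$. The rank there is therefore the rank on
$\Gamma$, which proves the claim.

Next, any lifts of a homogeneous basis of $\Gamma/\lambda\Gamma$ to
the corresponding steps of the filtration form an adapted frame. To
see this, compare them with an adapted frame lifting the same basis.
The transition endomorphism preserves every step and has a unit as
its determinant, so it is bijective on every step.

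Choose a homogeneous basis whose members with $p>\rho$ span the
kernel of $N_K$ on $\Gamma/\lambda\Gamma$, and lift it to $(v_p)$.
Put $v'_p=N_Kv_p$ for $p\le\rho$, and complete these elements to an
adapted frame. For $r>\rho$ the claim gives
$N_Kv_r=\sum_{p\le\rho}g_pv'_p$. This element lies in the step of
weight $w(v_r)$ and has class zero in $\Gamma/\lambda\Gamma$. Since
$w(v_p)=w(v'_p)$, the same holds for $\sum_{p\le\rho}g_pv_p$.
Subtracting this sum from $v_r$ gives the required frame.\eop

For $I\subset H$ define
\[
M_I=\{v\in\cV:\ [v]_K\in\im N_K\ \text{ for all }K\subset I\}.
\]

\begin{prop}\label{M}
1) Every element of $M_I$ is a sum of elements $\nabla_Kg$ with
$K\subset I$ and $g\in\cV^{<I\setminus K}$, and all such elements
lie in $M_I$.

2) $M_I$ has a finite filtration whose quotients are free over the
rings $\Ot_{D_K}$, $K\subset I$.

3) $M_I/\lambda M_I$ is the submodule of $E_b$ defined by the same
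conditions with $\theta$ in place of $\nabla$. For vertical $i$, the
module $\cV/M_I$ has no $z_i$-torsion.

4) For every $J\subset\{1,\dots,l\}$,
\[
M_H\cap\sum_{j\in J}z_j\cV=\sum_{j\in J}z_jM_{H\setminus\{j\}} .
\]
\end{prop}

\pf Let $M^{(r)}$ consist of the $v\in M_I$ such that $[v]_K=0$ for
all $K\subset I$ with $|K|>r$. Then $M^{(-1)}=0$ and
$M^{(|I|)}=M_I$. If $v\in M^{(r)}$ and $|K|=r$, then $[v]_K$ lies in
\[
P_K=\im N_K\cap G_K^{<I\setminus K}=N_KG_K^{<I\setminus K}
=\bigoplus_{p\le\rho}\Ot_{D_K}\cdot z_{S_p}v'_p .
\]
Here $S_p$ is the set of $i\in I\setminus K$ with $w_i(v'_p)=0$, and
the equalities follow from Lemma \ref{normal}.

Conversely, let $g\in\cV^{<I\setminus K}$ and $K'\subset I$. Then
$[\nabla_Kg]_{K'}$ is zero if $K'\not\subset K$, and it equals
$N_{K'}[\nabla_{K\setminus K'}g]_{K'}$ if $K'\subset K$. So
$\nabla_Kg\in M^{(r)}$, and
\[
M^{(r)}/M^{(r-1)}\simeq\bigoplus_{|K|=r}P_K .
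\]
This proves 1) and 2).

The same argument works at $\lambda=0$ with the reductions of the
frames, and it gives the quotients $P_K/\lambda P_K$. As $P_K$ has no
$\lambda$-torsion, the first part of 3) follows. The second part
holds because $\cV/M_I$ embeds in $\bigoplus_K{\rm Coker}\,N_K$, and
${\rm Coker}\,N_K$ is free over $\Ot_{D_K}$.

In 4), the inclusion of the right side in the left is clear. Take
$I=H$ and $v\in M^{(r)}\cap\sum_{j\in J}z_j\cV$, and let $|K|=r$. The
coefficient of $v'_p$ in $[v]_K$ is divisible by $z_{S_p}$, and it
lies in the ideal generated by the $z_j$ with $j\in J\setminus K$.
It therefore lies in the ideal generated by the monomials
$z_jz_{S_p\setminus\{j\}}$, $j\in J\setminus K$. Hence
\[
[v]_K=\sum_{j\in J\setminus K}z_jN_K[g_j]_K,\qquad
g_j\in\cV^{<H\setminus(K\cup\{j\})}.
\]
By 1), the element $v_K=\sum_jz_j\nabla_Kg_j$ belongs to the right
side of 4). Its class in $G_{K'}$ is zero for $K'\not\subset K$. So
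$v-\sum_{|K|=r}v_K$ lies in $M^{(r-1)}\cap\sum_{j\in J}z_j\cV$, and we
conclude by induction on $r$.\eop

\section{The intersection complex and the minimal extension}

Define $\cI^p(\cE_b)\subset\Omega^p_X(\log D)\otimes\cE_b$ as in
\S1, with $\nabla$ in place of $\theta$. Put $\zeta_i=dz_i/z_i$ for
$i\le l$ and $\zeta_i=dz_i$ for $i>l$. Then locally
\begin{equation}\label{local}
\cI^p(\cE_b)=\bigoplus_{|I|=p}M_{I\cap H}\,\zeta_I .
\end{equation}
The definition of $M_I$ gives $\nabla_iM_I\subset M_I$ for all $i$.
For $i\in H\setminus I$ it also gives
$\nabla_iM_I\subset M_{I\cup\{i\}}$ and
$z_iM_I\subset M_{I\cup\{i\}}$. So $\cI^{\bullet}(\cE_b)$ is a
complex. It is stable under exterior multiplication by
$\Omega^1_X(\log D_V)$ and under contraction with logarithmic vector
fields. By Proposition \ref{M}, 3), its reduction modulo $\lambda$
is the intersection Higgs complex.

For $K\subset I\subset H$ and $g\in\cV^{<I\setminus K}$ we have
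\[
z_I^{-1}\nabla_Kg=\Big(\prod_{i\in K}\eth_i\Big)
\big(z_{I\setminus K}^{-1}g\big),
\]
and all horizontal weights of $z_{I\setminus K}^{-1}g$ are less than
$1$. By Proposition \ref{M}, 1), it follows that
\begin{equation}\label{incl}
\cI^{\bullet}(\cE_b)\subset\Omega^{\bullet}_X\otimes\fE(*D_V).
\end{equation}

Call $E$ {\it non-integral} if none of its weights along the
vertical components is an integer. In that case the vertical weights
of $\cE_0$ are negative, and the same computation gives
$\cI^{\bullet}(\cE_0)\subset\Omega^{\bullet}_X\otimes\fE$ and
$\cI^n(\cE_0)\supset\omega_X\otimes\cE_{<1}$.

The next proposition is close to the comparison theorems in
\cite{cks, kk, mo3}. We need it for induced modules, and give a
direct proof.

\begin{prop}\label{resolution}
Suppose that $E$ is non-integral.

1) The complex $\cI^{\bullet}(\cE_0)\otimes_{\Ot_X}\cR_X$, with the
differential (\ref{diff}) for the identity map, has cohomology only
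in degree $n$. The natural map from this cohomology to
$\omega_X\otimes\fE$ is an isomorphism.

2) $\fE[\lambda^{-1}]=\fE(*D_V)[\lambda^{-1}]$.
\end{prop}

\pf Filter the complex by the order of the operators, shifted by
the degree. At $x$, the graded complex is
$\Gamma^{\bullet}=\cI^{\bullet}(\cE_0)_x\otimes B$, where
$B=\Ot_{X,x}[\xi_1,\dots,\xi_n]$. Its differential is multiplication
by $\sum\sigma_i\zeta_i$, with $\sigma_i=z_i\xi_i$ for $i\le l$ and
$\sigma_i=\xi_i$ for $i>l$. Contraction with the vector field dual
to $\zeta_i$ shows that $\sigma_i$ kills the cohomology. Let
$\mathfrak a$ be the ideal generated by the $\sigma_i$.

By Proposition \ref{M}, 2), the module $\Gamma^p$ has a finite
filtration with quotients free over rings $B/(z_i)_{i\in K}$, where
$|K|\le p$. The $\sigma_i$ with $i\notin K$ form a regular sequence
on such a quotient. So the local cohomology
$H^r_{\mathfrak a}(\Gamma^p)$ vanishes for $r+p<n$. Since the
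cohomology of $\Gamma^{\bullet}$ is $\mathfrak a$-torsion, it is the
abutment of the spectral sequence with these terms. Thus
$\Gamma^{\bullet}$, and hence the original complex, is exact in
degrees less than $n$.

The map to $\omega_X\otimes\fE$ is surjective because
$\cI^n(\cE_0)$ contains $\omega_X\otimes\cE_{<1}$. We prove that it
is injective. Write $\zeta=\zeta_1\wedge\dots\wedge\zeta_n$. In the
top cohomology we have the relations
\begin{align*}
v\zeta\otimes\eth_iP&=-\nabla_iv\,\zeta\otimes P
&&(i>l,\ v\in M_H),\\
z_iv\zeta\otimes\eth_iP&=-\nabla_iv\,\zeta\otimes P
&&(i\le l,\ v\in M_{H\setminus\{i\}}).
\end{align*}
By the first relation, any class is represented by a finite sum
$\sum v_\nu\zeta\otimes\eth^\nu$ with $\nu\in\mathbb N^l$ and
$v_\nu\in M_H$. Its image is zero precisely when
\begin{equation}\label{zero}
\sum_\nu(-\eth)^\nu\big((z_1\cdots z_l)^{-1}v_\nu\big)=0
\quad\text{in }\cE .
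\end{equation}
Let $r$ be the largest $|\nu|$ that occurs. If $r=0$, then
(\ref{zero}) gives $v_0=0$.

If $r>0$, take $\nu$ with $|\nu|=r$ and put $J=\{j:\nu_j>0\}$. Expand
(\ref{zero}) in a frame of $\cE_0$, as a Laurent series in the
variables $z_j$, $j\in J$. Only the term of index $\nu$ contributes
to the coefficient of $\prod_{j\in J}z_j^{-\nu_j-1}$, and we obtain
\[
\prod_{j\in J}\prod_{k=1}^{\nu_j}(\Res_j\nabla-k\lambda)\,
v_\nu|_{D_J}=0 .
\]
The eigenvalues of $\Res_j\nabla-k\lambda$ are of the form
$\fe(u+(k,0))$ with $u$ of weight in $(-1,0]$. They are nonzero, so
$v_\nu|_{D_J}=0$. By Proposition \ref{M}, 4), $v_\nu$ lies in
$\sum_{j\in J}z_jM_{H\setminus\{j\}}$. The second relation now
replaces the term of index $\nu$ by terms of lower order. Induction
on $r$ proves 1).

For 2), let $i$ be vertical. The operator $\eth_i$ induces the map
$z_i^{-1}\Res_i\nabla$ from $\cE_c/z_i\cE_c$ to
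$\cE_{c+\delta_i}/\cE_c$. Since $E$ is non-integral, the determinant
of this residue is a nonzero polynomial in $\lambda$. It becomes a
unit in $\Ot_X[\lambda^{-1}]$. Hence
$\cE_{c+\delta_i}\subset(\cE_c+\eth_i\cE_c)[\lambda^{-1}]$. This
proves 2), because $\fE(*D_V)$ is generated over $\cR_X$ by the
$\cE_c$ whose horizontal indices $c_i$ are less than $1$.\eop

\section{The logarithmic direct image}

We return to the map $f$ and fix $a$. Let $\cA\subset\cR_Y$ be the
subring generated by $\Ot_Y$ and $\lambda T_Y(-\log Q)$. In
coordinates with $Q=\{t_1\cdots t_k=0\}$, put
\[
\gamma_j=dt_j/t_j,\quad s_j=t_j\eth_j\quad(j\le k),\qquad
\gamma_j=dt_j,\quad s_j=\eth_j\quad(j>k).
\]
Both $\cA$ and $\cR_Y$ are locally free over $\Ot_Y$, and they are
coherent sheaves of rings with noetherian stalks. We identify
$\cA/\lambda\cA$ with $\cS$ by $s_j\mapsto-\eta_j$.

Since $\sum dt_j\otimes\eth_j=\sum\gamma_j\otimes s_j$, formula
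(\ref{diff}) defines a complex of right $f^{-1}\cA$-modules
\[
\cC^{\bullet}=\cI^{\bullet}(\cE_{f^*a})
\otimes_{f^{-1}\Ot_Y}f^{-1}\cA .
\]
It has no $\lambda$-torsion, and
$\cC^{\bullet}/\lambda\cC^{\bullet}=C^{\bullet}_a$. Put
\[
\cH^q=R^{q+m}f_*\cC^{\bullet} .
\]
These are coherent right $\cA$-modules. Indeed,
$R^rf_*\cC^p=R^rf_*\cI^p(\cE_{f^*a})\otimes\cA$ is coherent by
Grauert's theorem, and the hypercohomology spectral sequence is
$\cA$-linear.

Localization along $Q$ commutes with $f_+$, and it turns the
right side of the formula in Theorem 2 into $\omega_Y\otimes\cF^q$.
So the inclusion (\ref{incl}) gives $\cA$-linear maps
\[
\psi^q:\cH^q\to H^{q+m}\big(f_+(\fE(*D_V))\big)
=\omega_Y\otimes\cF^q .
\]
Set $\cW^q=\omega_Y(Q)\otimes\cF^q_a$. If
$\gamma=\gamma_1\wedge\dots\wedge\gamma_m$, the right action on it is
$(\gamma\otimes v)s_j=-\gamma\otimes s_jv$. Hence
$\cW^q/\lambda\cW^q$ is the Higgs sheaf $\omega_Y(Q)\otimes F^q_a$.

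The next lemma adapts Steenbrink's computation of the eigenvalues of
the residue of the Gauss--Manin connection \cite{st}.

\begin{lem}\label{image}
The image of $\psi^q$ is contained in $\cW^q$.
\end{lem}

\pf Since $\cW^q$ is locally free, it suffices to prove this at a
smooth point $y$ of $Q$. Let $Q_j$ be the component through $y$, and
write $t$ for its equation, $s=t\eth_t$ and $\mu_i=\mu_{ij}$. Near
$y$ we have $\cA t=t\cA$, and $s$ is central in $\cA/t\cA$. Right
multiplication by $t$ is injective on $\cC^{\bullet}$, so
\[
\cH^q/\cH^qt\subset R^{q+m}f_*(\cC^{\bullet}/\cC^{\bullet}t).
\]

The complex $\cC^{\bullet}t$ is obtained from $\cC^{\bullet}$ by
lowering each vertical index $(f^*a)_i$ by $\mu_i$. Lowering one
index by $1$ at a time, we get a finite filtration of
$\cC^{\bullet}/\cC^{\bullet}t$ with quotients
\[
\big(\cI^{\bullet}(\cE_c)/z_i\cI^{\bullet}(\cE_c)\big)
\otimes f^{-1}(\cA/t\cA),\qquad c_i\le\mu_ia_j .
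\]
Let $\iota$ be contraction with $z_i\partial/\partial z_i$ on such a
quotient. Modulo $z_i$, this vector field pairs to $\mu_i$ with
$f^*(dt/t)$ and to zero with the other $f^*\gamma_{j'}$. Therefore
\[
{\bf d}\iota+\iota{\bf d}=\Res_i\nabla+\mu_is .
\]
Here the residue acts on the coefficients in (\ref{local}), and $s$
acts by multiplication on either side.

By Proposition \ref{M}, 3), $M_I/z_iM_I$ embeds in $\cE_c/z_i\cE_c$.
It is thus killed by a product of factors $\Res_i\nabla-\fe(u)$ with
$u$ of weight $\le\mu_ia_j$. So the cohomology sheaves of the
quotient complex are killed by the product of the factors
$-s-\fe(u/\mu_i)$.

The fibre $f^{-1}(y)$ is compact, so finitely many such factors
suffice along it. The filtration and the hypercohomology spectral
sequence now give
\[
\cH^q_y\,\beta(-s)\subset\cH^q_y\,t ,
\]
where $\beta$ is a product of factors $T-\fe(u)$ with $u$ of weight
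$\le a_j$. Write $\psi^q(\cH^q_y)=\gamma\otimes\cG$. Then
$\beta(\nabla_t)\cG\subset t\cG$. Also $\cG$ lies in some
$\cF^q_{c,y}$, since $\cH^q_y$ is finitely generated over $\cA_y$.
Lemma \ref{lattice} completes the proof.\eop

We now introduce the twists. Work in a small polydisc around an
arbitrary point $y$, with $Q=\{t_1\cdots t_k=0\}$. For
$u=(u_1,\dots,u_k)\in(\mathbb R\times\mathbb C)^k$, let $\sigma_u$ be
the automorphism of $\cA$ that fixes $\Ot_Y$ and the $s_j$ with
$j>k$, and sends $s_j$ to $s_j+\fe(u_j)$ for $j\le k$. It extends to
$\cR_Y(*Q)$. For a right module $\mathcal M$, let $\mathcal M_u$ be
the same sheaf with $P$ acting through $\sigma_u^{-1}(P)$. Put
$A=\cA_y$ and $R=\cR_{Y,y}$.

\begin{prop}\label{twist}
For every $\alpha\in\mathbb C^k$ there is a $u$ with
$u_j=(-c_j,\alpha_j)$ for some real $c_j$, having the following
properties.

1) $\Tor^A_p((\cW^q_u)_y,R)=0$ for all $q$ and all $p>0$.

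2) There is a convergent spectral sequence of finitely generated
$R$-modules
\[
E_2^{-p,q}=\Tor_p^A\big((\cH^q_u)_y,R\big)\ \Longrightarrow\
(\cW^{q-p}_u)_y\otimes_AR ,
\]
whose edge map on $E_2^{0,q}$ is $\psi^q\otimes1$.
\end{prop}

\pf Take $c_j=a_j+\epsilon$ with $\epsilon>0$ small. Then
$\cE_{f^*c}=\cE_{f^*a}$ near $f^{-1}(y)$, and $\cF^q_c=\cF^q_a$ near
$y$. Moreover, $f^*c$ is not a jump of the first filtration along
any vertical component, and $c$ is not a jump of the second along
any component of $Q$.

Let $L(u)$ be the product of the bundles $L(u_j)$ in the variables
$t_j$, with module $\cL_u$ and generator $\ell_u$. Put
$E'=E\otimes f^*L(u)$, and mark the objects attached to it by a
prime. It is a non-integral tame harmonic bundle, and
$\cE'_0=\cE_{f^*a}\otimes\ell_u$. The twist does not change the
horizontal residues. In the differential (\ref{diff}) it replaces
$s_j$ by $\sigma_u(s_j)$. Thus $1\otimes\sigma_u$ identifies
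\[
\cC^{\bullet}_u\simeq\cI^{\bullet}(\cE'_0)\otimes f^{-1}\cA,
\qquad
\big(f_+(\fE(*D_V))\big)_u\simeq f_+(\fE'(*D_V)),
\]
compatibly with the inclusions (\ref{incl}).

The second identification gives $\cF'^q\simeq\cF^q\otimes\cL_u$. The
right side is the module of the tame harmonic bundle
$F^q\otimes L(u)$. By Theorem 1, 3), we can apply Lemma \ref{lattice}
in both directions, so the two filtrations agree at the smooth
points of $Q$. By local freeness they agree everywhere. Hence
$F'^q$ is non-integral along $Q$, and
\[
\cW^q_u=\omega_Y(Q)\otimes\cF'^q_0 .
\]
The logarithmic Spencer complex
$\Omega^{\bullet}_Y(\log Q)\otimes\cF'^q_0\otimes\cA$ is a locally
free resolution of this right $\cA$-module. Apply Proposition
\ref{resolution}, 1), on $Y$, with all components vertical. We obtain
1), together with
\begin{equation}\label{target}
\cW^q_u\otimes_{\cA}\cR_Y=\omega_Y\otimes\fF'^q
\subset\omega_Y\otimes\cF'^q .
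\end{equation}

By Proposition \ref{resolution}, 2), the function $t_1\cdots t_k$
acts bijectively on the cohomology of $(f_+\fE')[\lambda^{-1}]$. So
$\fT'^q[\lambda^{-1}]=0$. Since $\fT'^q$ has no $\lambda$-torsion, it
is zero. Theorem 2 therefore identifies $H^{q+m}(f_+\fE')$ with
(\ref{target}).

Finally, Proposition \ref{resolution}, 1), on $X$ says that
\[
\cI^{\bullet}(\cE'_0)\otimes\cR_X\to
\Omega^{\bullet}_X\otimes\fE'\otimes\cR_X
\]
is a quasi-isomorphism. Both complexes consist of modules induced
from $\Ot_X$, and $f^*\cR_Y$ is flat over $\Ot_X$. So the map remains
a quasi-isomorphism after tensoring with $f^*\cR_Y$ over $\cR_X$.
The terms of $\cC^{\bullet}_u$ are likewise induced from $\Ot_Y$, and
the projection formula gives
\[
f_+\fE'\simeq Rf_*\big(\cI^{\bullet}(\cE'_0)\otimes f^{-1}\cR_Y\big)
\simeq(Rf_*\cC^{\bullet}_u)\otimes^L_{\cA}\cR_Y .
\]
The spectral sequence in 2) is that of this derived tensor product.
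Its edge map and $\psi^q\otimes1$ are $R$-linear, and on $\cH^q_u$
both are induced by (\ref{incl}). They therefore coincide.\eop

\noindent{\bf The proof of Theorem A.} Call a finitely generated
$A$-module or $R$-module $M$ {\it negligible} if $M=M\lambda$. Call a
coherent $\cA$-module negligible if all its stalks are. We use
Lemmas \ref{serre} and \ref{nak} of the appendix, and prove by
descending induction on $q$ that
\[
\psi^q:\cH^q\to\cW^q
\]
has negligible kernel and cokernel. For large $q$ both sheaves
vanish.

Assume the assertion for all $q'>q$. Take any $y$ and $\alpha$, and
let $u$ be as in Proposition \ref{twist}. Negligibility is preserved
by twisting. By the inductive hypothesis and part 1) of that
proposition, $E_2^{-p,q'}$ is negligible for $p>0$ and $q'>q$. These
terms include all the other terms of total degree $q$, and all the
sources of differentials into position $(0,q)$. No differential
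leaves that position. Hence
\begin{equation}\label{edge}
\psi^q\otimes1:(\cH^q_u)_y\otimes_AR\to(\cW^q_u)_y\otimes_AR
\end{equation}
has negligible kernel and cokernel.

The cokernel of (\ref{edge}) is
$(({\rm Coker}\,\psi^q)_u)_y\otimes_AR$. As $y$ and $\alpha$ are
arbitrary, Lemma \ref{nak} shows that ${\rm Coker}\,\psi^q$ is
negligible. Using part 1) of the proposition again, we see that
$\Tor_1^A(((\im\psi^q)_u)_y,R)$ is negligible. So the map
\[
(({\rm Ker}\,\psi^q)_u)_y\otimes_AR\to(\cH^q_u)_y\otimes_AR
\]
has negligible kernel. Its image lies in the kernel of (\ref{edge}),
and is negligible too. By Lemma \ref{nak}, ${\rm Ker}\,\psi^q$ is
negligible. This completes the induction.

Now $\lambda$ acts bijectively on the kernel and the cokernel of
$\psi^q$, and injectively on $\cW^q$. It follows that $\lambda$ is
injective on $\cH^q$, and that $\psi^q$ is an isomorphism modulo
$\lambda$. The exact sequence
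\[
0\to\cC^{\bullet}\stackrel{\lambda}{\to}\cC^{\bullet}\to
C^{\bullet}_a\to0
\]
then gives
\[
R^{q+m}f_*C^{\bullet}_a=\cH^q/\cH^q\lambda\simeq
\omega_Y(Q)\otimes F^q_a .
\]
The maps $\psi^q$ are globally defined and $\cA$-linear, and they
are induced by inclusions that are compatible with $a\le a'$. So
the isomorphism has all the stated properties.\eop

\section{The relative complex and the applications}

\noindent{\bf The proof of Theorem B.} The forms $f^*\gamma_j$ have
no residues along $D_H$. By log smoothness they are part of a local
frame of $\Omega^1_X(\log D)$ which consists of the $\zeta_i$,
$i\in H$, and of forms without residues along $D_H$. Formula
(\ref{local}) remains valid in such a frame. So $I^{\bullet}_a$ is
locally the tensor product of the exterior algebra on the
$f^*\gamma_j$ with $I^{\bullet}_{X/Y,a}$, as a graded module.

Filter $C^{\bullet}_a$ by the degree in $\cS$ minus the degree of the
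form. The graded differential is $-\tau$, the Koszul differential of
$\eta_1,\dots,\eta_m$. Consequently the inclusion of the subcomplex
\[
f^*\omega_Y(Q)\otimes I^{\bullet-m}_{X/Y,a}\subset
I^{\bullet}_a\otimes1\subset C^{\bullet}_a
\]
is a quasi-isomorphism. Theorem A and the projection formula give
$F^q_a\simeq R^qf_*I^{\bullet}_{X/Y,a}$.

To find the Higgs field, take a cocycle in a \v Cech resolution of
the relative complex and lift it to a cochain $v$ of
$I^{\bullet}_a$. Its total differential has the form
$\sum f^*\gamma_j\wedge v_j$. By definition, the Gauss--Manin map
sends $[v]$ to $\sum\gamma_j\otimes[v_j]$. Let $\beta_j$ be the
contraction of $\gamma$ with $\eta_j$. The total differential of
$f^*\beta_j\wedge v$ for the complex $C^{\bullet}_a$ is
\[
f^*\gamma\wedge v_j-f^*\gamma\wedge v\otimes\eta_j .
\]
Hence $\eta_j[v]=[v_j]$, as required.\eop

\noindent{\bf Remark.} Suppose that $D_H$ is smooth, with local
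equation $z$, and that its residue $N$ is nilpotent. Let
$W_{\bullet}$ be the weight filtration of $N$ on the graded piece of
$E_b$ of weight zero. Consider the subcomplex of
$I^{\bullet}_{X/Y,a}$ in which the coefficients of the terms
containing $dz/z$ project to $W_{-2}$, and the other coefficients
project to $W_0$. For $d=1$ this is the $L^2$ Dolbeault complex of
\cite{dps}. Since ${\rm Ker}\,N\subset W_0$ and $NW_0=W_{-2}$, the
map $N$ is an isomorphism from $\Gr/W_0$ to $\im N/W_{-2}$. The
quotient of $I^{\bullet}_{X/Y,a}$ by the subcomplex is therefore
acyclic. So the formula in terms of weights holds in every relative
dimension when $D_H$ is smooth.

\vskip .3cm\noindent{\bf The proof of Theorem C.} By Mochizuki's
Kobayashi--Hitchin correspondence \cite{mo2}, the parabolic Higgs
bundles of tame harmonic bundles on a projective pair are exactly
the polystable ones with vanishing characteristic numbers. Apply
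this on $X$ to obtain the harmonic bundle $E$, and on $Y$ to $F^q$.
The first assertion then follows from Theorem A.

In the second assertion the harmonic bundle is purely imaginary,
and the fibre at $\lambda=1$ of its twistor module is the minimal
extension of $L$. Purely imaginary twistor modules are stable under
projective direct images, and passing to $\lambda=1$ commutes with
these direct images \cite{sa, mo1}. So $F^q$ is the harmonic bundle
of the local system $IH^q(f^{-1}(y),L)$, and Theorem A applies
again.\eop

\noindent{\bf The proof of Theorem D.} The hypothesis makes every
$N_K$ surjective, so $I^p_a=\Omega^p_X(\log D)\otimes E_b$. The
Koszul complex of $\theta$ minus the tautological form is a locally
free resolution of ${\bf E}_b\otimes\omega_X(D)[-n]$ on
$T^*_X(\log D)$. Its pull-back by $\kappa$ is $C^{\bullet}_a$. Since
$q+m-n=q-d$, the assertion is Theorem A.\eop

\noindent{\bf Remark.} If $E$ comes from a polarized variation of
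Hodge structure, then $(**)$ is graded, and each graded piece is a
bounded complex of coherent $\mathcal O_X$-modules. By Theorem A,
every such piece has locally free higher direct images. For the
trivial bundle and $a=0$ the pieces are the complexes
\[
\big\{\Omega^p_X(\log D_V)\otimes
f^*{\rm Sym}^{p-r}T_Y(-\log Q)\big\}_p,\qquad r\le n .
\]
The case $r=n$ is the local freeness of $R^if_*\omega_X(D_V)$, proved
by Koll\'ar for projective maps \cite{ko}.

\vskip 1cm\noindent{\bf APPENDIX:} We prove here the two facts about
negligible modules used in \S5. The notation is that of \S5.

\begin{lem}\label{serre}
On a negligible module, $\lambda$ acts bijectively. Submodules,
quotients and extensions of negligible modules are negligible. If
$M$ is a negligible $A$-module, then all $\Tor^A_p(M,R)$ are
negligible.
\end{lem}

\pf The element $\lambda$ is central, and a surjective endomorphism
of a noetherian module is injective. This gives the first
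assertion. For a submodule $N\subset M$, the chain
$N\subset N\lambda^{-1}\subset N\lambda^{-2}\subset\cdots$ is
stationary, so $N=N\lambda$. Quotients and extensions are clear.
Finally, the modules $\Tor^A_p(M,R)$ are finitely generated over
$R$, and $\lambda$ acts bijectively on them by functoriality.\eop

\begin{lem}\label{nak}
Let $\mathcal M$ be a coherent right $\cA$-module. Suppose that for
every $y\in Y$ and every $\alpha\in\mathbb C^k$ there is a $u$, with
$u_j=(-c_j,\alpha_j)$, such that $(\mathcal M_u)_y\otimes_AR$ is
negligible. Then $\mathcal M$ is negligible.
\end{lem}

\pf The sheaf $\overline{\mathcal M}=\mathcal M/\mathcal M\lambda$ is
locally finitely presented over $\mathcal O_Y[s_1,\dots,s_m]$. Take
coordinates centred at $y$. Modulo $\lambda$, the map $A\to R$ sends
$s_j$ to $t_j\xi_j$ for $j\le k$ and to $\xi_j$ for $j>k$, where
$\xi_j$ is the class of $\eth_j$. Evaluate at $y$ and at an arbitrary
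$\xi$. The hypothesis says that the fibre of $\overline{\mathcal M}$
vanishes at
\[
(y;\ \alpha_1,\dots,\alpha_k,\ \xi_{k+1},\dots,\xi_m).
\]
As $y$, $\alpha$ and $\xi$ are arbitrary, all fibres of
$\overline{\mathcal M}$ vanish.

Choose a finite presentation over a neighbourhood $U$ of a point
$y$. Its minors $p_i\in\mathcal O(U)[s]$ that generate the zeroth
Fitting ideal have no common zero in $U\times\mathbb C^m$.
Homogenize them with a new variable $s_0$, obtaining $P_i$. The
common zeros of the $P_i$ lie in $\{s_0=0\}$. By the analytic
Nullstellensatz at $(y,0)$, we have $s_0^N=\sum g_iP_i$ for some $N$
and some convergent power series $g_i$. Take the part of degree $N$
in $(s_0,s)$ and put $s_0=1$. This shows that the $p_i$ generate the
unit ideal of $\mathcal O_{Y,y}[s]$. Hence
$\overline{\mathcal M}_y=0$.\eop

\end{document}
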